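# The Baum–Bott rationality conjecture holds only in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baum and Bott conjectured in 1972 that the residues of a codimension $q$ holomorphic foliation are rational in all degrees above $q+1$. We prove this for $q=1$ on every complex manifold and disprove it for every $q\ge2$. We also determine which numbers occur on projective manifolds. The top-degree residues are exactly the algebraic numbers. Allowing all degrees, one obtains exactly the Kontsevich–Zagier periods, up to powers of $2\pi i$.

## 1. Introduction

Lärkäng [L] compared the algebraic and analytic descriptions of the Grothendieck residue and of its extensions to supports of positive dimension. With Kaufmann and Wulcan he carried the analytic theory over to foliations, representing Baum–Bott residues by residue currents [KLW]. At an isolated zero of a vector field these are Grothendieck residues, hence algebraic in the data. In general little has been known about their values, which are the subject of this paper.

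Let $M$ be a complex manifold of dimension $n$. A foliation $\mathcal F$ of codimension $q\ge1$ is an involutive coherent subsheaf of $T_M$ whose quotient $N$ is torsion-free of rank $q$. Its singular set $S$ is the locus where $N$ is not locally free. Let $Z$ be a compact connected component of $S$, and let $\varphi$ be a homogeneous polynomial of degree $l$ in the Chern classes, with $q<l\le n$. Baum and Bott [BB] localize $\varphi(N)$ to a class
$$\operatorname{Res}_\varphi(\mathcal F,Z)\in H_{2n-2l}(Z;\mathbb C)\cong H^{2l}(M,M\setminus Z;\mathbb C).$$
For $l=q+1$ this class can vary continuously with $\mathcal F$. For $l\ge q+2$ they proved that it is rigid.

**Rationality conjecture** [BB, p. 287]. *If $\varphi$ has rational coefficients and $l\ge q+2$, then $\operatorname{Res}_\varphi(\mathcal F,Z)$ is a rational class.*

Some accounts exclude $l=n$. Our results cover both versions.

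### Previous results

- Suwa [Su1] proved rationality of certain residues of foliations of complete intersection type.
- Sertöz [Ser] and Brasselet–Suwa [BS] showed that Baum–Bott and Nash residues differ by a rational class, which gave further cases.
- Corrêa–Suwa [CSu] proved that rationality is preserved by suitable pull-backs.
- Corrêa–Seade [CSe] proved the conjecture for smooth components with product charts and an invertible semisimple transverse linear part of maximal resonance rank.
- Barbassa [Ba] proved that, for $q=1$ and $M$ projective, residues are *complex* combinations of algebraic cycles on $Z$. He raised the same question in higher codimension.

To my knowledge no counterexample was known, and the conjecture was open even on threefolds.

### New results

**Theorem A.** *Let $q\ge2$ and $q+2\le l\le\min(2q,n)$. There is a codimension $q$ foliation on a projective $n$-fold, with a smooth singular component $Z$, for which $\operatorname{Res}_{c_1^l}(\mathcal F,Z)$ is not rational. For $(n,q,l)=(4,2,4)$ there is an example with residue $6\sqrt2-8$.*

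**Theorem B.** *The conjecture holds for all codimension one foliations on all complex manifolds.*

Thus four is the smallest dimension of a counterexample.

A *residue number* is a number $\langle\operatorname{Res}_\varphi(\mathcal F,Z),\sigma\rangle$, where $M$ is projective, $\varphi$ is rational of degree $l\ge q+2$, and $\sigma\in H_{2l}(M,M\setminus Z;\mathbb Q)$. The conjecture predicts that these numbers are rational. Let $\mathcal P$ be the ring of periods of Kontsevich and Zagier [KZ].

**Theorem C.**

*(a) The residue numbers with $l=n$ are exactly the algebraic numbers.*

*(b) Every residue number lies in $(2\pi i)^{-l}\mathcal P$. Conversely, for every $p\in\mathcal P$ there is $k\ge0$ such that $(2\pi i)^kp$ is a residue number.*

*(c) The number $24\pi$ occurs for $(n,q,l)=(6,3,5)$. The corresponding residue is not a complex combination of algebraic cycles on $Z$.*

Part (c) answers Barbassa's question negatively.

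The examples were suggested by Cutkosky's divisors of irrational volume on projective bundles over abelian varieties [Cu], and by their variants in [KLM, BN]. Theorem B rests on a reciprocity law with values in $\bigwedge^2_{\mathbb Q}\mathbb C$, reminiscent of the Dehn invariant.

## 2. Residues

Put $U=M\setminus S$, and let $\mathcal N=\det N$, a line bundle on $M$. On $U$ the foliation is locally given by a submersion $(f_1,\dots,f_q)$. The $df_j$ generate an ideal $I$ of smooth forms with $dI\subset I$ and $I^{q+1}=0$. A connection on $N|_U$ or $\mathcal N|_U$ is *basic* if its connection forms lie in $I$, in the frames determined by the $df_j$. For $l>q$, the characteristic forms of basic connections vanish, and so do the transgression forms between them.

Near $Z$, resolve $N$ by a finite complex $\mathcal E_\bullet$ of real-analytic vector bundles. Let $\nabla$ be any family of connections on $\mathcal E_\bullet$. Off $Z$, let $\nabla'$ be a family compatible with the differentials and with a basic connection on $N$. The residue is the relative de Rham class of
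$$\bigl(\varphi(\nabla),\ \varphi(\nabla',\nabla)\bigr),\tag{2.1}$$
where the second entry is the transgression form. It is independent of all choices; see [BB] and [Su2, Ch. VI].

**Lemma 2.1.** *Let $\sigma$ be a smooth $2l$-chain in $U\cup Z$ with boundary in $U$. Let $\nabla$ be a connection on $\mathcal N$ near $\sigma$ that is basic near $\partial\sigma$. Then*
$$\langle\operatorname{Res}_{c_1^l}(\mathcal F,Z),\sigma\rangle=\int_\sigma c_1(\nabla)^l.$$

*Proof.* For $\varphi=c_1^l$, the pair (2.1) involves only the connections induced on $\det\mathcal E_\bullet=\mathcal N$. Hence the pairing is $\int_\sigma\varphi(\nabla)-\int_{\partial\sigma}\varphi(\nabla',\nabla)$ for any basic connection $\nabla'$ on $\mathcal N|_U$. The second integrand vanishes. ∎

## 3. The construction

Let $A=(\mathbb C/\mathbb Z[i])^m$. For a symmetric matrix $H$ put
$$x_H=\tfrac i2\sum H_{ab}\,dz_a\wedge d\bar z_b,\qquad\text{so that}\qquad\int_Ax_H^m=m!\det H.$$
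If $H$ has integer entries, then $x_H$ is a real $(1,1)$-form with integer periods. So $-x_H$ is the Chern form of a Hermitian holomorphic line bundle $L_H$. In suitable local fibre coordinates its metric is $\|u\|^2=|u|^2e^{\pi z^TH\bar z}$.

Fix the following data.

- Symmetric integer $m\times m$ matrices $H_0,\dots,H_r$, with $r\ge1$. Write $H(b)=\sum b_jH_j$ and $P(t)=\det H(1,t_1,\dots,t_r)$.
- A connected projective manifold $B$ of dimension $r-1$ and a dense Zariski open subset $B^\circ$.
- Regular functions $\lambda_0=1,\lambda_1,\dots,\lambda_r$ on $B^\circ$, none identically zero.
- An algebraic subbundle $K\subset B^\circ\times\mathbb C^m$ of rank $\kappa\ge1$ with $H(\lambda(s))K_s=0$ for all $s\in B^\circ$.

Let $X$ be the fibre product over $A$ of the $\mathbb P^1$-bundles compactifying $L_{H_0},\dots,L_{H_r}$. Put $M=X\times B$, a projective manifold. Let $u_j$ be the fibre coordinates and $\rho_j=\|u_j\|^2$. Off $\{u_j=0,\infty\}$ we have the global form
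$$\theta_j=\frac1{2\pi i}\,\partial\log\rho_j=\frac1{2\pi i}\frac{du_j}{u_j}+\frac1{2i}\,\bar z^TH_j\,dz,\qquad d\theta_j=x_{H_j}.$$
Put $\Theta=\sum\lambda_j\theta_j$, and consider the distribution
$$ds=0,\qquad dz\in K_s,\qquad\Theta=0.$$
When $dz\in K_s$, the term $\bar z^TH(\lambda)\,dz$ vanishes, and the last equation becomes $\sum\lambda_j\,du_j/u_j=0$. So the distribution is meromorphic on $M$. It is integrable, with local first integrals
$$s_1,\dots,s_{r-1},\qquad k_a(s)\cdot z,\qquad\sum\lambda_j(s)\log u_j,\tag{3.1}$$
where the $k_a(s)$ form a basis of the annihilator of $K_s$. Let $\mathcal F$ be the resulting foliation of $M$. We have
$$n=m+2r,\qquad q=m+r-\kappa,$$
and we put $l=m+r+1=q+\kappa+1$.

The wedge product of the differentials of (3.1) is
$$\Omega=2\pi i\,\bigwedge ds_i\wedge\bigwedge(k_a\cdot dz)\wedge\Theta.$$
Over $B^\circ$ it has simple poles along $u_j=0,\infty$ and no other divisorial zeros or poles. Clearing the poles shows that the singular set over $B^\circ$ consists of two kinds of points: those where two of the $u_j$ lie in $\{0,\infty\}$, and those where $u_j\in\{0,\infty\}$ and $\lambda_j=0$ for some $j$. Let $Z$ be the connected component of $S$ containing $\{u_0=u_1=0\}$.

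**Proposition 3.1.**

*(a) If $r=1$, then $Z\cong A$, $l=n$, and with $\lambda=\lambda_1$,*
$$\operatorname{Res}_{c_1^l}(\mathcal F,Z)=(-1)^l(l-1)!\int_1^\lambda(t^{-l}-1)P(t)\,dt.$$

*(b) Suppose $r\ge2$ and $l$ is odd. Let $\xi$ be a polynomial form on $\mathbb C^r$ with $d\xi=P\,dt_1\wedge\dots\wedge dt_r$. For every $\gamma\in H_{r-1}(B^\circ;\mathbb Q)$ there is $\sigma\in H_{2l}(M,M\setminus Z;\mathbb Q)$ with*
$$\langle\operatorname{Res}_{c_1^l}(\mathcal F,Z),\sigma\rangle=2(l-1)!\int_\gamma(\lambda_1,\dots,\lambda_r)^*\xi.$$

In (a) the path of integration is irrelevant, since $\deg P\le l-2$.

*Proof.* Let $e$ be the local frame of $\mathcal N$ dual to $\Omega$. It has simple zeros along $u_j=0,\infty$. Two choices of $e$ differ by a nowhere zero holomorphic function of $s$. A partition of unity therefore gives local $(1,0)$-forms $\vartheta$ on $B^\circ$ such that
$$\nabla e=2\pi i\Bigl(\vartheta+\sum b_j\theta_j\Bigr)e$$
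defines a connection for any smooth functions $b_j$ of $(\rho,s)$.

This connection extends across $u_j=0$ if $b_j=1$ nearby, and across $u_j=\infty$ if $b_j=-1$ nearby. It is basic on any open subset of $U$ where $b$ is proportional to $(\lambda_0,\dots,\lambda_r)$, because $\vartheta,\Theta\in I$. Its Chern form is given by
$$-c_1(\nabla)=d\vartheta+\sum db_j\wedge\theta_j+x_{H(b)}.$$

Let $C$ be an $(r+1)$-chain in $(\rho,s)$-space, and let $\sigma$ be its preimage in $M$, a $2l$-chain. We integrate first over the circles $\arg u_j$, as in the Duistermaat–Heckman formula. Only terms containing every $\theta_j$ survive. These contain $db_0\wedge\dots\wedge db_r$, which already has top degree on $C$, so $d\vartheta$ does not contribute. Hence
$$\int_\sigma c_1(\nabla)^l=\pm\,l!\int_C F(b)\,db_0\wedge\dots\wedge db_r,\qquad F(b)=\det H(b).\tag{3.2}$$

(a) Take $C=[0,1]^2$. Then $\sigma$ is a tubular neighbourhood of $Z$, and with its complex orientation the sign in (3.2) is $(-1)^l$. By a partition of unity, choose $b$ so that

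- $b_0=1$ near $\rho_0=0$;
- $b_1=1$ near $\rho_1=0$;
- $b_1=\lambda b_0$ near the other two sides of the square.

Lemma 2.1 applies. The loop $b(\partial C)$ runs through $(1,1)$, $(1/\lambda,1)$, $(1,\lambda)$ along the complex lines $b_1=1$, $b_1=\lambda b_0$, $b_0=1$. By homogeneity,
$$l\,F\,db_0\wedge db_1=d\bigl(F\cdot(b_0\,db_1-b_1\,db_0)\bigr).$$
This primitive vanishes on the middle line. The residue is therefore
$$(-1)^l(l-1)!\Bigl(-\int_1^{1/\lambda}F(t,1)\,dt-\int_1^\lambda F(1,t)\,dt\Bigr).$$
Substituting $t\mapsto1/t$ in the first integral gives (a).

(b) Take $\sigma=\sigma_0\times\gamma$, where
$$\sigma_0=\{\rho_1\le1,\ \rho_2=\dots=\rho_r=1\}\subset X.$$
Its boundary lies in $U$. For $r\ge2$ the singular set over $B^\circ$ is connected, so $\sigma\subset U\cup Z$.

Choose $h(\rho_0)$ equal to $1$ near $0$ and to $-1$ near $\infty$. Choose $\chi(\rho_1)$ equal to $0$ near $0$ and to $1$ near $1$. Lemma 2.1 applies to
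$$b=(h,\ 1-\chi+\chi h\lambda_1,\ h\lambda_2,\dots,h\lambda_r).$$
Put $\Phi(b)=\int_0^{b_1}F\,db_1$, which is homogeneous of degree $m+1$. Apply Stokes' theorem in (3.2) to the primitive $\Phi\,db_0\wedge db_2\wedge\dots\wedge db_r$. The faces of $C$ contribute as follows.

- On $\rho_0=0,\infty$ we have $db_0=0$.
- On $\rho_1=0$ the form is a polynomial in $h,\lambda_2,\dots,\lambda_r$ times $dh\wedge d\lambda_2\wedge\dots\wedge d\lambda_r$. Its integral vanishes, because polynomial $(r-1)$-forms on $\mathbb C^{r-1}$ are exact and $\gamma$ is a cycle.
- On $\rho_1=1$ the form is $h^{l-1}dh\wedge\lambda^*\xi_0$, where $\xi_0=\Phi(1,t)\,dt_2\wedge\dots\wedge dt_r$.

Now $\xi-\xi_0$ is exact, and $\int_{-1}^1h^{l-1}dh=2/l$. Orienting $\sigma$ suitably gives (b). ∎

## 4. Irrational residues

**Proof of Theorem A.** Take $r=\kappa=1$, $m=2$ and
$$H_0=\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad H_1=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad P=t^2-2,\qquad\lambda=\sqrt2.$$
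Then $(n,q,l)=(4,2,4)$, and Proposition 3.1(a) gives
$$\operatorname{Res}_{c_1^4}(\mathcal F,Z)=6\Bigl[-\frac1t+\frac2{3t^3}-\frac{t^3}3+2t\Bigr]_1^{\sqrt2}=6\sqrt2-8.$$

For general $(q,l)$ put $m=l-2$ and $\kappa=l-q-1$. The hypotheses give $1\le\kappa\le m/2$. Take the direct sum of $\kappa$ copies of the pair $(H_0-3H_1,H_1)$ and $m-2\kappa$ copies of the $1\times1$ pair $(1,0)$. Then $P=((t-3)^2-2)^\kappa$, and the kernel at $\lambda=3+\sqrt2$ has dimension $\kappa$.

The residue is $R(3+\sqrt2)$, where $R\in\mathbb Q[t,t^{-1}]$ has derivative $\pm(l-1)!\,(t^{-l}-1)P(t)$. This derivative has no zero strictly between $3-\sqrt2$ and $3+\sqrt2$. So the residue differs from its Galois conjugate and is irrational.

For $n>l$, pull the foliation back to $M\times\mathbb P^{n-l}$ and apply Lemma 2.1 to $\sigma\times\{\mathrm{point}\}$. ∎

As a check, the fourfold has four singular components. Two have residue $6\sqrt2-8$ and two have residue $-6\sqrt2-8$. Their sum agrees with $\int_Mc_1(\mathcal N)^4=32(\det H_0+\det H_1)=-32$.

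The next lemma is a standard linearization, in the spirit of Valiant and of Helton–McCullough–Vinnikov.

**Lemma 4.1.** *Given $r$ and $d$, the following holds for all large $m$. Every $P\in\mathbb Q[t_1,\dots,t_r]$ of degree at most $d$ is a nonzero rational multiple of $\det(H_0+\sum t_jH_j)$ for some symmetric integer $m\times m$ matrices $H_j$.*

*Proof.* Let $w$ be the column of monomials of degree at most $d$, ordered by degree, and write $P=v^Tw$. Every monomial other than $1$ is a variable times an earlier monomial. So $Gw=e_1$ for a unipotent triangular matrix $G$ with affine-linear entries. By the Schur complement formula,
$$\det\begin{pmatrix}0&G&e_1\\G^T&0&v\\e_1^T&v^T&0\end{pmatrix}=\pm2\,v^TG^{-1}e_1=\pm2P.$$
Clear denominators and add an identity block. ∎

**Every algebraic number is a top-degree residue.** Let $\alpha\in\overline{\mathbb Q}$. Write $\mathbb Q(\alpha)=\mathbb Q(\lambda)$, where all conjugates $\lambda^{(1)},\dots,\lambda^{(g)}$ of $\lambda$ have real part greater than $1$. Let $Q$ be the minimal polynomial of $\lambda$. For $l>2g$ consider the $\mathbb Q$-linear map
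$$J_l:\mathbb Q[t]_{<g}\to\mathbb Q(\lambda),\qquad T\mapsto\int_1^\lambda(1-t^{-l})\,QT\,dt.$$
Identify $\mathbb Q(\lambda)\otimes\mathbb C$ with $\mathbb C^g$. As $l\to\infty$, the complexification of $J_l$ converges to
$$T\mapsto\Bigl(\int_1^{\lambda^{(j)}}QT\,dt\Bigr)_{j}.$$
This limit is injective. Indeed, for $T$ in its kernel, the polynomial $\int_1^tQT$ has degree at most $2g$, has $g$ double zeros, and also vanishes at $1$.

So $J_l$ is bijective for large $l$. Fix $l$ large enough that Lemma 4.1 also applies, with $m=l-2$ and $d=2g-1$. Solve $J_l(T)=\alpha$, and apply Proposition 3.1(a) with $\kappa=1$ to matrices representing $QT$. Then $\alpha$ is the residue of a rational multiple of $c_1^n$. ∎

## 5. Transcendental residues

**Proof of Theorem C(c).** Take $m=r=2$ and
$$H(1,t)=\begin{pmatrix}1+t_1&t_2\\t_2&1-t_1\end{pmatrix},\qquad P=1-t_1^2-t_2^2.$$
Let $B^\circ=\{P=0\}$, let $B\cong\mathbb P^1$ be its completion, and put $\lambda_j=t_j$ and $K=\ker H(1,t)$. Then $(n,q,l)=(6,3,5)$. For the real unit circle $\gamma$, Proposition 3.1(b) gives
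$$\langle\operatorname{Res}_{c_1^5}(\mathcal F,Z),\sigma\rangle=48\iint_{t_1^2+t_2^2\le1}(1-t_1^2-t_2^2)\,dt_1dt_2=24\pi.$$

It remains to show that $\sigma=\sigma_0\times\gamma$ has intersection number zero with every irreducible curve $Y\subset Z$. Let $X^\circ=\{u_1,u_2\ne0,\infty\}$. Then $\partial\sigma_0\subset X^\circ$ and $X^\circ\times B^\circ\subset U$.

If $Y$ lies over a point of $B$, move $\gamma$ off that point within $B^\circ$. Otherwise $Y$ is disjoint from $X^\circ\times B$. Since $\gamma$ bounds in $B$, the class of $\sigma$ vanishes in $H_{10}(M,X^\circ\times B)$. In both cases the intersection number is zero. ∎

**Lemma 5.1.** *Let $0\ne p\in\mathcal P$. There is a smooth, geometrically connected hypersurface $V\subset\mathbb A^r$ over $\mathbb Q$, with $r\ge2$, such that*
$$(2\pi i)^kp=\int_\gamma\xi_0$$
*for some $k\ge0$, some $\gamma\in H_{r-1}(V(\mathbb C);\mathbb Q)$, and some polynomial $(r-1)$-form $\xi_0$ over $\mathbb Q$.*

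*Proof.* By [HM, Chs. 11–12] we can write $p=\int_\Delta\eta$. Here $\eta$ is a regular $d$-form on a smooth $d$-dimensional variety $Y_0$ over $\mathbb Q$, and $\Delta$ is a rational relative cycle with boundary in a normal crossings divisor $D$. After blowing up, the components $D_1,\dots,D_a$ of $D$ are smooth.

*Removing the boundary.* Let $f_j$ be the canonical section of $\mathcal O(D_j)$, and put
$$Y=\{(y,u,v):\ u_j\in\mathcal O(D_j)_y,\ v_j\in\mathbb A^1,\ u_jv_j=f_j(y)\}.$$
Near a point of $Y_0$, the $f_j$ that vanish there are part of a coordinate system, and $df_j\wedge dv_j/v_j=du_j\wedge dv_j$. So $Y$ is smooth, and $\eta\wedge\bigwedge dv_j/v_j$ is a regular form of top degree on it.

Choose $\Delta$ and metrics on the $\mathcal O(D_j)$ to be semialgebraic. The part of $\{|u_j|=|v_j|\ \forall j\}$ over $\Delta$ is a $(d+a)$-chain, equal to $\Delta\times(S^1)^a$ off $D$. Over $\partial\Delta$ at least one circle collapses, so this chain is a cycle. The period over it is $\pm(2\pi i)^ap$.

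*Passing to a hypersurface.* Jouanolou's device [J] replaces $Y$ by an affine variety that is an affine-space bundle over it. This does not change cohomology. So assume $Y=\{g_1=\dots=g_b=0\}\subset\mathbb A^N$, of codimension $c\ge1$.

The Gysin residue $H^{j+2c-1}(\mathbb A^N\setminus Y)\to H^j(Y)$ is surjective in algebraic de Rham cohomology, and passing to tubes multiplies periods by $\pm(2\pi i)^c$. The smooth hypersurface $\{\sum y_ig_i=1\}$ is an affine-space bundle over $\mathbb A^N\setminus Y$. Hence $(2\pi i)^{a+c}p$ is a period of this hypersurface in degree $s=d+a+2c-1\ge1$.

Since $p\ne0$ and the hypersurface is affine, its dimension is at least $s$. Cut it by a general rational affine subspace of dimension $r=s+1$. By the affine Lefschetz theorem [GM], the section $V$ is connected and $H_s(V)$ surjects onto $H_s$ of the hypersurface. Finally, de Rham classes on $V$ are represented by polynomial forms. ∎

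**Every period occurs.** Take $V=\{Q=0\}$, $\gamma$ and $\xi_0$ from Lemma 5.1. Since $V$ is smooth, $Q$ and its partial derivatives generate the unit ideal. So $d\xi_0\equiv dQ\wedge\tau$ modulo $Q$, for some polynomial form $\tau$ over $\mathbb Q$. The form $\xi=\xi_0-Q\tau$ has the same periods on $V$, and
$$d\xi=P\,dt_1\wedge\dots\wedge dt_r\qquad\text{with }Q\mid P.$$

Represent $P$ by Lemma 4.1, with $m+r$ even. The matrix $H(1,t)$ has a nonzero kernel vector over the function field of $V$. This gives a rational map $V\dashrightarrow\mathbb P^{m-1}$. Let $B$ be a resolution of the projective closure of $V$ on which this map is regular. Let $B^\circ$ be the preimage of $V$, and let $K$ be the resulting line subbundle.

The map $\lambda:B^\circ\to V$ is proper and birational between smooth varieties. It is therefore surjective on rational homology, so $\gamma$ lifts. No $\lambda_j$ vanishes identically, since $V$ has a nonzero period and so is not a hyperplane. By Proposition 3.1(b), after rescaling $\sigma$, the number $(2\pi i)^kp$ is a residue number. ∎

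## 6. No other numbers occur

We complete the proof of Theorem C. Let $M$ be projective and $l\ge q+2$. Choose an algebraic locally free resolution $\mathcal E_\bullet$ of $N$. Formula (2.1) defines a class in $H^{2l}(M,U;\mathbb C)$ whose summands are the residues at the components of $S$.

**Reduction to $\overline{\mathbb Q}$.** Spread out $M$, $S$, $Z$, $\mathcal E_\bullet$ and the regular foliation of $U$ over a smooth connected $\overline{\mathbb Q}$-variety $T$. After shrinking $T$, the family of triples $(M_t,S_t,Z_t)$ is topologically locally trivial [V]. Formula (2.1) gives a class in each $H^{2l}(M_t,U_t;\mathbb C)$.

These classes are locally constant, by the rigidity argument of Baum–Bott and Heitsch. Over a holomorphic disc in $T$ with coordinate $t$, choose a connection on the relative normal bundle whose connection forms lie in the ideal $(df_1,\dots,df_q,dt)$. It is basic on each fibre. The $(q+2)$-nd power of this ideal vanishes, so (2.1) defines a relative class on the whole family over the disc. This class restricts to the given ones.

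We may therefore assume that all the data are defined over $\overline{\mathbb Q}$.

**An algebraic representative.** Use Jouanolou's device to choose affine-space bundles $\widetilde M\to M$ and $\widetilde U\to\widetilde M|_U$ with affine total spaces. On a smooth affine variety, vector bundles admit algebraic connections and exact sequences of bundles split. So we may take $\nabla$ algebraic on $\widetilde M$. On $\widetilde U$, the Bott partial connection of the pulled-back foliation extends to an algebraic basic connection, and we may take $\nabla'$ algebraic as well.

By (2.1), the class $(2\pi i)^l\operatorname{Res}_\varphi(\mathcal F,Z)$ lies in the algebraic de Rham cohomology of $(M,M\setminus Z)$ over $\overline{\mathbb Q}$. Its values on rational relative cycles belong to $\mathcal P$ [HM, Chs. 11–12]. This proves (b).

If $l=n$, the residue is the integral over $M$ of its image in $H^{2n}(M)$. Classes in $H^{2n}_{\mathrm{dR}}(M/\overline{\mathbb Q})$ have integrals in $(2\pi i)^n\overline{\mathbb Q}$. This proves (a). ∎

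## 7. Codimension one

From now on $q=1$ and $M$ is any complex manifold. The foliation is given by an integrable $\mathcal N$-valued one-form with zero set $S$. A submanifold is *invariant* if this form pulls back to zero on it.

### 7.1. Reduction

We have $\operatorname{Res}_{c_1^2}(\mathcal F,Z)=\sum_W\mathrm{BB}(W)[W]$. Here $W$ runs over the codimension two irreducible components of $Z$, and $\mathrm{BB}(W)$ is the Baum–Bott index on a transverse surface.

Let $p_j=j!\,\mathrm{ch}_j$. A rational $\varphi$ can be written as
$$\varphi=a\,c_1^l+\sum_{j\ge2}\psi_j\cdot(p_j-c_1^j)$$
with rational coefficients. The residue of $p_j-c_1^j$ is $j!$ times the localized Chern character of the complex $\mathcal E_\bullet\to\mathcal N$, which is exact off $Z$. So it is rational; compare [BS]. Also, $\operatorname{Res}_{\psi\varphi}=\psi(N)\cap\operatorname{Res}_\varphi$ whenever $\deg\varphi\ge2$. It therefore suffices to treat $c_1^3$.

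Put $\Lambda=\bigwedge^2_{\mathbb Q}\mathbb C$. The map $a\mapsto a\wedge1$ embeds $\mathbb C/\mathbb Q$ in $\Lambda$. Hence Theorem B follows from the identity
$$\sum_W(\mathrm{BB}(W)\wedge1)\otimes\bigl(c_1(\mathcal N)\cap[W]\bigr)=0\quad\text{in }\Lambda\otimes H_{2n-6}(Z;\mathbb Q).\tag{7.1}$$

We shall build a class $\delta_W$ that trivializes each summand on a Zariski open part of $W$. We then show that the boundary terms of these classes cancel.

### 7.2. Three invariants

A plane singularity is *reduced* if a generating vector field has eigenvalues $\alpha_1\ne0$ and $\alpha_2$ with $\alpha_2/\alpha_1\notin\mathbb Q_{>0}$. It has exactly two formal separatrices, which are smooth and transverse. Suppose $\mathcal F$ is locally the product of such a singularity with a polydisc, along a singular submanifold $V$. Then each separatrix $\Sigma$ is a formal hypersurface along $V$, whose functions are locally $\mathcal O_V[[x]]$.

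**Separatrices.** Let $\omega$ be a one-form defining $\mathcal F$, possibly with divisorial zeros. Write $\Sigma=\{y=0\}$ and $\omega=g\,dy+y\alpha$. Assume that $g|_\Sigma$ vanishes only along $V$. The meromorphic form
$$\eta=\frac{dg-\alpha}{g}\Big|_\Sigma\tag{7.2}$$
is characterized by $d\omega=\eta\wedge\omega$ along $\Sigma$, and it is closed by integrability. Multiplying $\omega$ by $f$ adds $df/f$ to $\eta$.

Locally $\eta=\nu\,dx/x+dF$, with $\nu\in\mathbb C$ and $F\in\mathcal O_V((x))$. The primitive $\nu\log x+F$ can be continued along paths in $V$: a change of $x$ by a unit is absorbed into $F$ through a logarithm of that unit. The only ambiguity is the choice of this logarithm. So the monodromy, divided by $2\pi i$, is a class $\mu\in H^1(V;\mathbb C/\mathbb Z\nu)$. Thus
$$\nu\wedge\mu\in H^1(V;\Lambda)$$
is well defined. If monodromy exchanges the two separatrices, we replace $V$ by its double cover.

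When $\omega$ has no divisorial zeros, $\nu$ is the variation index $\operatorname{Var}(\Sigma)$ of Khanedani and Suwa [KS]. At a reduced singularity,
$$\mathrm{BB}\equiv\operatorname{Var}(\Sigma_1)+\operatorname{Var}(\Sigma_2)\pmod{\mathbb Z}.\tag{7.3}$$
Indeed, for eigenvalue ratio $t\ne0$ the three numbers are $2+t+t^{-1}$, $1+t$ and $1+t^{-1}$. For the formal saddle-node $x^{k+1}dy-y(1+tx^k)dx$ they are $2k+2+t$, $k+1+t$ and $1$. See [Br, Ch. 3].

**Linear holonomy.** Along a loop in a leaf $C$, a local first integral $x$ vanishing on $C$ returns as $e^{-2\pi ih}x+O(x^2)$. This defines $h_C\in H^1(C;\mathbb C/\mathbb Z)$. In a convergent separatrix, its value on a small loop around the singular locus is $\operatorname{Var}$.

**The Bott class.** For a regular codimension one foliation, a basic connection has $c_1(\nabla)^2=0$. Its Cheeger–Simons character [ChS] is therefore a class $\beta\in H^3(\,\cdot\,;\mathbb C/\mathbb Z)$. This class is independent of the basic connection and compatible with transverse restriction. On a small sphere linking a codimension two singular set, its value is $\mathrm{BB}$ modulo $\mathbb Z$.

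### 7.3. Good models

Let $W^\circ$ be a codimension two submanifold that contains all nearby singular points. A *model* along $W^\circ$ is a finite composition $\pi$ of blow-ups of a neighbourhood of $W^\circ$. The centres must be invariant, must be finite coverings of $W^\circ$, and must be contained in or disjoint from each earlier exceptional component.

Each component of the exceptional divisor $E$ is then a $\mathbb P^1$-bundle over a covering of $W^\circ$. The non-invariant components are called *dicritical*.

The model is *good* if the singular set of $\pi^*\mathcal F$ is a finite, possibly empty, covering of $W^\circ$, and every point satisfies one of the following conditions.

- **(r)** The foliation is $dx_1=0$, and the components of $E$ through the point are coordinate hyperplanes.
- **(s)** The foliation is the product of a reduced plane singularity with a polydisc, and the components of $E$ through the point are invariant.

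The next lemma is a form of generic equireduction [CM]. We include a proof that allows dicritical components.

**Lemma 7.1.** *Each $W$ has a good model along a dense Zariski open subset $W^\circ$.*

*Proof.* Along a codimension two singular component, the product structure holds where $\mathcal F$ has $n-2$ independent tangent vector fields. This locus is Zariski open, and the transverse type is constant on it. So (r) and (s) are constructible conditions.

Call a codimension two subvariety that maps onto $W$ *bad* if its general point satisfies neither condition. A bad subvariety is a component of the singular set, a component of the tangency locus of a dicritical component, or an invariant intersection of two dicritical components. So there are finitely many, and all are invariant.

Blow them up, resolve the ambient space, and repeat. These are proper modifications, and they are models over a Zariski open subset of $W$. If the process stops, removing a further proper analytic subset of $W$ gives a good model.

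Otherwise there is an infinite chain of bad centres $C_j$. At a very general point of $W$, take coordinates $(x,y,z_1,\dots,z_{n-2})$ with $W=\{x=y=0\}$. Let $k$ be the algebraic closure of the field of meromorphic germs in $z$. The $C_j$ form a chain of infinitely near points of $\operatorname{Spec}k[[x,y]]$.

The foliation is singular along every $C_j$. If it were not, some $C_j$ would lie in the zero set of a holomorphic first integral. By embedded resolution of plane curves, this integral and the equation of $E$ would eventually become units times monomials. That gives (r) or (s).

Write a defining form as $\omega'+\sum g_i\,dz_i$, where $\omega'$ involves only $dx$ and $dy$. Vector fields in the $(x,y)$-directions that annihilate $\omega'$ are tangent to $\mathcal F$. They preserve its singular set, so they vanish along $C_j$. Hence $\omega'\ne0$, and the plane foliation it defines over $k$ is singular at every $C_j$. By Seidenberg's theorem [Se], it is reduced from some stage on.

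Take its separatrices as formal coordinate axes. All later $C_j$ are then corners, and $\omega'=g_0\Omega'$ for a nowhere vanishing logarithmic form $\Omega'$. Corner blow-ups preserve this property of $\Omega'$. Along an infinite chain of corner blow-ups, any finitely many nonzero series become units times monomials, totally ordered by divisibility. So for large $j$ we have $E\subset\{xy=0\}$, and $\mathcal F$ is given by
$$\Omega=a\,\frac{dx}x+b\,\frac{dy}y+\sum g_i\,dz_i$$
with at least one coefficient a unit.

Suppose that neither $a$ nor $b$ is a unit, and say $g_1=1$. Integrability gives
$$x\,\partial_xb-y\,\partial_ya=a\,\partial_{z_1}b-b\,\partial_{z_1}a.$$
Set $y=0$ and compare orders in $x$. This shows $y\mid b$, and symmetrically $x\mid a$. Then $\mathcal F$ is regular along $C_j$, a contradiction.

So $a$ or $b$ is a unit. Then $xy\Omega$ generates $\mathcal F$, its $(dx,dy)$-part is reduced, and $xy\,g_i\in(ya,xb)$. By faithful flatness, at general points of $C_j$ there are holomorphic tangent fields of the form $\partial_{z_i}+(\ast)\partial_x+(\ast)\partial_y$. Thus $\mathcal F$ is a product there, and the components of $E$ are separatrices. This is (s), again a contradiction. ∎

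### 7.4. The reciprocity law

Suppose that $\mathcal F$ is defined by a global one-form $\omega$ without divisorial zeros, and let $\pi$ be a good model along $W^\circ$. For a dicritical component $D$, the foliation $\mathcal F|_D$ is regular. Let $\beta_D$ be its Bott class, and let $m_D$ be the vanishing order of $\pi^*\omega$ along $D$. Define
$$\delta=\sum_\Sigma\pi_*(\nu_\Sigma\wedge\mu_\Sigma)+\sum_Dm_D\wedge\Bigl(\pi_*\beta_D-\sum_{C\subset D}\pi_*h_C\Bigr)\ \in H^1(W^\circ;\Lambda).\tag{7.4}$$
The notation is as follows.

- $\Sigma$ runs over the separatrices along the singular set that are not contained in $E$. Their invariants $\nu_\Sigma,\mu_\Sigma$ are computed from $\pi^*\omega$.
- $C$ runs over the intersections of $D$ with invariant components of $E$. These are leaves of $\mathcal F|_D$.
- $\pi_*$ is the transfer for coverings, and integration over the fibres for $D$.

**Lemma 7.2.** *If $n=3$, two good models give the same class $\delta$ outside a discrete subset of $W^\circ$.*

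*Proof.* Remove a discrete set and take the union of the two trees of infinitely near centres. This gives a model obtained from either one by blowing up invariant curves. We may assume that each such curve is contained in or disjoint from the singular set. So it suffices to consider one blow-up of a good model, with centre $C$.

If $C$ is singular, the new divisor is invariant and carries two reduced singular curves, one on each old separatrix. The model stays good, and no term of (7.4) changes.

If $C$ is regular, then locally $\mathcal F$ is $dx=0$ and $C=\{x=y=0\}$. At most one dicritical component $D$ contains $C$, and we may take it to be $\{y=0\}$. The new divisor is invariant. It carries one singular curve, on the strict transform of the leaf $\Sigma=\{x=0\}$. The model stays good, and $(D,\mathcal F|_D)$ is unchanged. There are three cases.

1. If $\Sigma\subset E$, no term changes.
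2. If $\Sigma\not\subset E$ and there is no such $D$, the new term has $\nu_\Sigma=0$.
3. If $\Sigma\not\subset E$ and $C\subset D$, then $\pi^*\omega$ is a unit times $y^{m_D}dx$. So $\nu_\Sigma=m_D$ and $\mu_\Sigma\equiv h_C$ modulo $\mathbb Z$. The new separatrix contributes $m_D\wedge h_C$. The intersection of $D$ with the new divisor contributes $-m_D\wedge h_C$. ∎

We use Cano's resolution theorem [Ca] in the following form. The normal forms are also recalled in [CSp, §2].

> A germ of codimension one foliation at $0\in\mathbb C^3$ admits a finite sequence of blow-ups, with smooth invariant centres and normal crossings exceptional divisor $E$, with the following property. At each point there are formal coordinates and $\tau\in\{1,2,3\}$ such that the components of $E$ are coordinate hyperplanes and the foliation is generated by
> $$x_1\cdots x_\tau\sum_{j\le\tau}a_j(x_1,\dots,x_\tau)\frac{dx_j}{x_j}.$$
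> Here $a_1$ is a unit, each $a_j$ is a unit times a monomial not involving $x_j$, and for $\tau=2$ the plane singularity is reduced.

**Proposition 7.3.** *Let $\omega$ be a germ of integrable one-form at $0\in\mathbb C^3$ whose zero set is a curve $\Gamma$. Then $\delta$ has total value zero on the oriented link of $\Gamma$.*

*Proof.* Take Cano's resolution over a small closed ball, and enlarge $\Gamma$ by the images of the centres. The resolution is a good model along each punctured branch. By Lemma 7.2 we may use it to compute $\delta$. The added branches contribute zero, since the identity is a good model along them.

Call a singular point *special* if $\tau=3$ or if it lies on a dicritical component. In the second case $\tau=2$, and the singular curve crosses that component transversally. There are finitely many special points.

*Step 1: separatrices continue through points with $\tau=3$* (compare [CC]). Choose analytic coordinates in which the three singular curves are the axes. Write the formal separatrix containing the $x$- and $z$-axes as $y=\sum_{j\ge1}\phi_j(z)x^j$.

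The vector $(1,\phi_1)$ is an eigenvector of the linear part of the foliation on the planes $z=\text{const}$. So $\phi_1$ is algebraic over $\mathbb C\{z\}$, hence convergent. Let $\alpha_1(z)$ be its eigenvalue and $\alpha_2(z)$ the other one. Invariance expresses $(j\alpha_1-\alpha_2)\phi_j$ as a polynomial in the earlier $\phi_i$, with coefficients holomorphic on a fixed disc. For $z\ne0$ the singularity is reduced, so $j\alpha_1-\alpha_2\ne0$. Thus every $\phi_j$ is holomorphic on that disc.

*Step 2: loops around special points.* At a special point, let $\Sigma\not\subset E$ be a separatrix. Take coordinates $(x,z)$ on it such that $x=0$ is a singular curve $V$, and $z=0$ is either the second singular curve or the trace of the dicritical component $D$.

By the normal form, the function $g|_\Sigma$ in (7.2) is a unit times a monomial. Integrating the closed form $\eta$ term by term gives
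$$\eta=\nu\,\frac{dx}x+\nu'\,\frac{dz}z+dF,$$
with $F$ a single-valued Laurent series. So $\nu\wedge\mu$ takes the value $\nu\wedge\nu'$ on the small loop in $V$ around the point. In the dicritical case $\nu'=m_D$.

*Step 3: summation.* Consider the normalized singular curves together with a choice of non-exceptional separatrix. They form a compact Riemann surface with boundary. Its boundary is homologous to the sum of the small loops around the special points.

At a point with $\tau=3$, the two singular curves in a given $\Sigma$ contribute $\nu\wedge\nu'+\nu'\wedge\nu=0$. So the first sum in (7.4) has, on the link, the value
$$-\sum_Dm_D\wedge s_D.\tag{7.5}$$
Here $s_D$ is the sum of the $\nu_\Sigma$ over the singular points on $D$ and their non-exceptional separatrices.

Each $D$ is a compact surface, possibly with boundary. The singularities of $\mathcal F|_D$ are exactly the special points on $D$, and they are reduced. Modulo $\mathbb Z$, each $\nu_\Sigma$ is the variation index of $\Sigma\cap D$. Each $h_C(\partial C)$ is the sum of the variation indices along $C$. So (7.3) gives
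$$\beta_D(\partial D)\equiv\sum\mathrm{BB}(\mathcal F|_D)\equiv s_D+\sum_Ch_C(\partial C)\pmod{\mathbb Z}.$$
The second sum in (7.4) therefore has the value $\sum_Dm_D\wedge s_D$, which cancels (7.5). ∎

### 7.5. Proof of (7.1)

Choose good models along sets $W^\circ$ that avoid the other components of $S$. After shrinking $W^\circ$, for each dicritical $D$ either all fibres are tangent to $\mathcal F$ or none is.

On the $\mathbb C^*$-bundle of frames of $\mathcal N^{-1}$, the pulled-back foliation is defined by a global one-form, locally $t\omega$. Formula (7.4) gives a class $\delta_W$ on the part of this bundle over $W^\circ$.

*The value on the fibre.* On the fibre circle, every $\mu_\Sigma$ equals $1$. The dicritical terms vanish there, because they are pulled back from $W^\circ$. So $\delta_W$ has the value $(\sum\nu_\Sigma)\wedge1$, summed over the non-exceptional separatrices above a point $w\in W^\circ$.

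Evaluate the Bott class on a small sphere linking $W$ at $w$. This shows that $\mathrm{BB}(W)$ is congruent modulo $\mathbb Z$ to the sum of the indices $\mathrm{BB}$ above $w$. On each fibre $\mathbb P^1$ of an invariant exceptional component, the variation indices sum to an integer, by linear holonomy. Now (7.3) gives $\sum\nu_\Sigma\equiv\mathrm{BB}(W)$. Hence
$$\delta_W(\text{fibre})=\mathrm{BB}(W)\wedge1.$$

*The boundary terms.* Let $\widetilde W\to W$ be a resolution that is an isomorphism over $W^\circ$ and in which the complement of $W^\circ$ is a divisor. On the total space of $\mathcal N^{-1}$ over $\widetilde W$, the residue divisor of $\delta_W$ is cohomologous to zero. Restrict this relation to the zero section and push forward to $Z$. We obtain
$$(\mathrm{BB}(W)\wedge1)\otimes\bigl(c_1(\mathcal N)\cap[W]\bigr)=\sum_T\delta_W(\ell_{W,T})\otimes[T].$$
Here $T$ runs over the $(n-3)$-dimensional components of $W\setminus W^\circ$. The cycle $\ell_{W,T}$ is the link of $T$ in $W$ at a general point, lifted by a local frame of $\mathcal N^{-1}$. It remains to prove that $\sum_{W\supset T}\delta_W(\ell_{W,T})=0$ for each $T$.

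*Slicing.* At a general point of $T$, choose coordinates $(y,z)\in\mathbb C^3\times\mathbb C^{n-3}$ with $T=\{y=0\}$. Let $Y$ be the graph $z=f(y)$ of a general polynomial map of degree at most two with $f(0)=0$.

At $y\ne0$ the one-jet of $f$ is arbitrary. By Sard's theorem, off the origin $Y$ is transverse to the strata of $S$, and off $S$ it is tangent to $\mathcal F$ only at isolated points. So the zero set of the germ $\omega|_Y$ is the curve $\Gamma=Y\cap\bigcup W$. Its link is the sum of the $\ell_{W,T}$.

Restrict the good models to $Y$. Condition (s), and transversality along invariant exceptional components, are automatically preserved. Transversality along dicritical components and their intersections is preserved over $w\in\Gamma$ unless $T_w\Gamma$ lies in one of finitely many hyperplanes of $T_wW$. By Sard's theorem again, this happens at only countably many $w$.

Choose the radius of the link to avoid these points. Near the link the restricted models are good, and each term of (7.4) restricts to the corresponding term for $\omega|_Y$. Proposition 7.3 now gives $\sum_W\delta_W(\ell_{W,T})=0$. This proves (7.1) and Theorem B. ∎
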